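\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\MS}{M\setminus\Sigma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\Gb}{\overline\Gamma}
\newcommand{\tr}{\operatorname{tr}}
\newenvironment{pf}{\noindent{\bf Proof:}}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{Complete solutions of fully nonlinear Yamabe equations\\ singular along submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Sigma$ be a finite disjoint union of closed submanifolds, of dimensions $d_i\ge1$, in a closed Riemannian manifold $(M^n,g)$. We prove that $\MS$ carries a complete conformal metric of constant $\sigma_k$-curvature, with Schouten tensor in the positive cone $\Gamma_k$, if and only if two conditions hold: some conformal metric on $M$ has its Schouten tensor in $\Gamma_k$, and the Schouten tensor of each product $\mathbb H^{d_i+1}\times S^{n-d_i-1}$ lies in the closure of $\Gamma_k$. The same criterion holds for every concave curvature function of Caffarelli--Nirenberg--Spruck type. The proof places small dilates of a fast decaying radial solution on the normal fibres of $\Sigma$, as Mazzeo and Pacard did for the scalar curvature, and uses barriers where the equation degenerates.
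\end{abstract}

\tableofcontents

\section{Introduction and statements of main results}

We determine which submanifolds of positive dimension are singular sets of complete conformal metrics of constant positive $\sigma_k$-curvature, and we answer the same question for general concave functions of the Schouten tensor. We begin with the $\sigma_k$-curvature on the sphere, where the result is simplest to state.

Throughout, $(M,g)$ is a smooth closed connected Riemannian manifold of dimension $n\ge3$. The set $\Sigma\subset M$ is a nonempty finite disjoint union of smooth closed connected submanifolds $\Sigma_i$, of dimensions $1\le d_i\le n-1$. The Schouten tensor is
\[
A_g=\frac1{n-2}\Big(\mathrm{Ric}_g-\frac{R_g}{2(n-1)}\,g\Big),
\]
and $\lambda(g)$ is the vector of eigenvalues of $g^{-1}A_g$. Let $\sigma_k$ be the $k$-th elementary symmetric function and $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. The singular version of the $\sigma_k$-Yamabe problem of Viaclovsky \cite{V} asks for a complete metric $\hat g$ on $\MS$, conformal to $g$, with
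\begin{equation}
\sigma_k(\lambda(\hat g))=1,\qquad \lambda(\hat g)\in\Gamma_k. \label{eq:sk}
\end{equation}
The complement of an equatorial $S^d$ in $S^n$ is conformal to $\mathbb H^{d+1}\times S^{n-d-1}$. The Schouten tensor of this product has eigenvalues $\frac12\lambda^{(d)}$, where
\[
\lambda^{(d)}=(\underbrace{-1,\dots,-1}_{d+1},\underbrace{1,\dots,1}_{n-d-1}).
\]

\begin{theorem}\label{th:sphere}
Let $M$ be the round sphere. Then (\ref{eq:sk}) has a complete conformal solution on $S^n\setminus\Sigma$ if and only if $\sigma_j(\lambda^{(d_i)})\ge0$ for all $i$ and all $j\le k$.
\end{theorem}

For $k=1,2,3$ the condition says that $n-2d_i-2$ is at least $0$, $\sqrt n$ and $\sqrt{3n-2}$ respectively.

When $k=1$, the bound on the dimension goes back to Schoen and Yau \cite{SY}. Existence is due to Mazzeo and Pacard \cite{MP}, and to Pacard \cite{P} when $d_i=(n-2)/2$. For $k\ge2$ the equation is fully nonlinear. Bounds for the dimension of the singular set were found by Chang, Hang and Yang \cite{CHY}, Gonz\'alez \cite{G}, and Guan, Lin and Wang \cite{GLW}. Solutions with isolated singularities, which we do not consider, are constructed in \cite{MS,SS}.

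The work closest to ours is that of Espinal and Gonz\'alez \cite{EG}. They adapted the method of \cite{MP} to the case $k=2$, $d_i<(n-2-\sqrt n)/2$, and conjectured that the product model gives the threshold for every $k$. Recently Li, Liu and Ma \cite{LLM} proved the corresponding dimension bound for solutions of (\ref{eq:sk}) on the sphere, and studied ends of the critical dimension to show that it is sharp. The new part of Theorem~\ref{th:sphere} is thus the existence of solutions for arbitrary $\Sigma$, in the whole range of dimensions when $k\ge3$ and at its endpoint when $k=2$.

Neither the sphere nor the algebraic structure of $\sigma_k$ plays a role in our proof. Let $\Gamma\subset\RR^n$ be an open convex symmetric cone with $\Gamma_n\subset\Gamma\subset\Gamma_1$. Let $f\in C^\infty(\Gamma)\cap C^0(\Gb)$ be symmetric, concave and homogeneous of degree one, with
\[
f>0\ \text{ and }\ f_j=\del f/\del\lambda_j>0\ \text{ in }\Gamma,\qquad f=0\ \text{ on }\del\Gamma .
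\]
These are the usual structure conditions, cf.\ \cite{CNS}. They hold for $\sigma_k^{1/k}$ and $(\sigma_k/\sigma_l)^{1/(k-l)}$, $l<k$, on $\Gamma_k$. We call a metric $\hat g$ \emph{admissible} if $\lambda(\hat g)\in\Gamma$ everywhere.

\begin{theorem}\label{th:main}
The following statements are equivalent.
\begin{enumerate}
\item[(a)] $\MS$ carries a complete admissible metric $\hat g$, conformal to $g$, with $f(\lambda(\hat g))=1$.
\item[(b)] $\MS$ carries a complete admissible metric conformal to $g$.
\item[(c)] $M$ carries an admissible metric conformal to $g$, and $\lambda^{(d_i)}\in\Gb$ for every $i$.
\end{enumerate}
\end{theorem}

We do not assume that the equation $f=1$ can be solved on $M$, and there is no hypothesis of nondegeneracy or conformal flatness. The main implication is (c)$\Rightarrow$(a), which we prove in the following form. Here $\rho$ is the distance to $\Sigma$.

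\begin{theorem}\label{th:exist}
Suppose that $g$ is admissible and that $\lambda^{(d_i)}\in\Gb$ for every $i$. For every large $S$ there is a complete admissible metric $\hat g_S=e^{-2u_S}g$ on $\MS$ with $f(\lambda(\hat g_S))=1$. On each compact subset of $\MS$, $u_S-S$ is bounded independently of $S$, so there are infinitely many such metrics. If $\lambda^{(d_i)}\in\Gamma$, then $\rho^2e^{-2u_S}\to\frac12f(\lambda^{(d_i)})$ at $\Sigma_i$.
\end{theorem}

The starting point is the idea of \cite{MP}. One does not use the dilation invariant product metric as a model. One uses instead a radial solution on the normal space which is asymptotic to the product at the origin but decays faster at infinity. Its small dilates are almost invisible away from $\Sigma$, and the linearized operator is solved, uniformly in the dilation parameter, in a space on which it is surjective but not injective. The new difficulty is that away from $\Sigma$ the Schouten tensor then approaches $\del\Gamma$. For the scalar curvature the limiting equation is linear, but in general it is degenerate elliptic. We therefore linearize only very close to $\Sigma$ and use barriers elsewhere.

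The radial solutions are constructed in \S2. After fixing notation in \S3, we build approximate solutions in \S4 and describe the plan of the proof in \S5. The linear analysis is in \S6, the barrier method in \S7, and the fixed point argument in \S8. The necessity of (c) is proved in \S9.

\section{Singular radial solutions on $\RR^n\setminus\RR^d$}

\subsection{Algebraic preliminaries}

Since metrics can be rescaled, we may assume that $f(1,\dots,1)=1$. For a symmetric matrix $A$, the expressions $A\in\Gamma$ and $f(A)$ refer to its eigenvalues, and $|A|$ is the operator norm. Viewed in this way, $\Gamma$ is a convex cone and $f$ is smooth and concave on it. The gradient $f'(A)$ is diagonal in any eigenbasis of $A$, with entries $f_j$, and $f_i\ge f_j$ when $\lambda_i\le\lambda_j$. Put $\cF(A)=\tr f'(A)$ and $A\cdot B=\tr AB$. Concavity and homogeneity give, for $A\in\Gamma$ and $B\in\Gb$,
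\begin{equation}
f'(A)\cdot A=f(A),\quad f'(A)\cdot B\ge0,\quad \cF(A)\ge1,\quad nf(A)\le\tr A. \label{eq:basic}
\end{equation}
The first lemma is a version of an inequality of Lin and Trudinger \cite{LT}.

\begin{lemma}\label{le:neg}
Let $A\in\Gamma$, and let $e$ be a unit vector with $\langle Ae,e\rangle\le-\kappa|A|$, $\kappa>0$. Then $\langle f'(A)e,e\rangle\ge\kappa^2n^{-2}\cF(A)$.
\end{lemma}
\begin{pf}
Order the eigenvalues increasingly and let $\lambda_m$ be the last negative one. Then $0<\sum f_j\lambda_j\le(nf_m-\kappa f_1)|A|$. Hence $f_j\ge\kappa f_1/n\ge\kappa\cF/n^2$ for $j\le m$. The projection of $e$ on the first $m$ eigenvectors has squared length at least $\kappa$.
\end{pf}

Fix $d\ge1$ and let $N=n-d$. Let $P_t,P_\theta,P_y$ be the projections on the summands of $\RR\oplus\RR^{N-1}\oplus\RR^d$, and write $[a,b,c]=aP_t+bP_\theta+cP_y$. Define
\[
A(q)=\tfrac12\big[-(1-q^2),\ 1-q^2,\ -(1-q)^2\big].
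\]
Then $A'(q)=[q,-q,1-q]$ and $A''=[1,-1,-1]$, and $A(0)$ has eigenvalues $\frac12\lambda^{(d)}$. For $|q|<1$, $A(q)$ is a positive multiple of $[-1,1,-\frac{1-q}{1+q}]$. This last matrix increases with $q$, and its trace is negative near $q=-1$.

Until \S9 we assume that $\lambda^{(d)}\in\Gb$. Since $\Gamma\subset\Gamma_1$, this implies $N\ge d+2$. Let $-\beta$ be the smallest $q\in(-1,0]$ with $A(q)\in\Gb$, and set
\begin{equation}
A_*=A(-\beta)\in\del\Gamma,\qquad D_*=A'(-\beta)=\frac{2\beta}{1-\beta^2}A_*+\frac{1+\beta}{1-\beta}P_y. \label{eq:Dstar}
\end{equation}

\begin{lemma}\label{le:trans}
There is a constant $c_0>0$ such that the following hold whenever $|D-D_*|\le c_0$ or $|D-P_t|\le c_0$.
\begin{enumerate}
\item If $A\in\Gamma$ and $|A-A_*|<c_0$, then $f'(A)\cdot D\ge c_0\cF(A)$.
\item If $A\in\Gb$, $\tau>0$, and both $A$ and $A+\tau D$ are at distance less than $c_0$ from $A_*$, then $A+\tau D\in\Gamma$ and $f(A+\tau D)\ge f(A)+c_0\tau$.
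\end{enumerate}
Moreover there is a matrix $\ell=[\ell_t,\ell_\theta,\ell_y]\ge0$ of trace one with $\ell\cdot B\ge0$ for $B\in\Gb$, $\ell\cdot A_*=0$, $\ell\cdot D_*\ge c_0$ and $\ell\cdot A''\le0$.
\end{lemma}
\begin{pf}
The first and third entries of $A_*$ are negative. By Lemma~\ref{le:neg}, $f'(A)\cdot P_t$ and $f'(A)\cdot P_y$ are therefore at least $c\,\cF(A)$ for $A\in\Gamma$ near $A_*$. Also $f'(A)\cdot A_*\ge0$, and $|f'(A)\cdot E|\le|E|\,\cF(A)$ for any $E$. With (\ref{eq:Dstar}) this proves the first assertion.

If $A\in\Gamma$, then $f$ increases at rate at least $c_0$ along the segment from $A$ to $A+\tau D$, so the segment cannot reach $\del\Gamma$. If $A\in\del\Gamma$, apply this to $A+\eta I$ and let $\eta\downarrow0$. This proves the second assertion.

Finally let $\ell$ be a limit point of $f'/\cF$ at $A_*+\eta I$ as $\eta\downarrow0$. Its first three properties follow from (\ref{eq:basic}) and the first assertion. The equation $\ell\cdot A_*=0$ gives $\ell_t\le(N-1)\ell_\theta$, hence the last one.
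\end{pf}

In particular $A_*+\tau P_t\in\Gamma$ for $\tau>0$, $A(q)\in\Gamma$ for $-\beta<q<1$, and $[-1,1,0]\in\Gamma$. Thus $\beta>0$ exactly when $\lambda^{(d)}\in\Gamma$.

\subsection{The radial equation}

On $\RR^n\setminus\RR^d$ let $r=e^{-t}$ be the distance to $\RR^d$. Then $r^{-2}$ times the flat metric is the product metric $dt^2+d\theta^2+e^{2t}dy^2$. Recall that
\begin{equation}
A_{e^{-2u}g}=A_g+\nabla^2u+\nabla u\otimes\nabla u-\tfrac12|\nabla u|^2g. \label{eq:conf}
\end{equation}
Hence $e^{-2W(t)}$ times the product metric is admissible, with $f=1$, if and only if
\begin{equation}
A(W')+W''P_t\in\Gamma,\qquad f\big(A(W')+W''P_t\big)=e^{-2W}. \label{eq:ode}
\end{equation}

\begin{proposition}\label{pr:ode}
(i) If $\beta>0$, then (\ref{eq:ode}) has a solution on $\RR$, with $|W'|<1$, such that
\begin{itemize}
\item $e^{-2W}+|W'+\beta|+|W''|\le Ce^{\beta t}$ for $t\le0$, and $W(t)+\beta t\to0$ as $t\to-\infty$;
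\item $W'\to0$, $W''\to0$ and $e^{-2W}\to\frac12f(\lambda^{(d)})$ as $t\to+\infty$.
\end{itemize}
(ii) If $\beta=0$, then for every large $S$ there is a solution $W_S$ on $[0,\infty)$ with
\[
W_S(0)=S,\quad W_S'\ge0,\quad W_S'+|W_S''|\le Ce^{-2S},\quad \int_0^\infty e^{-W_S}\,dt=\infty .
\]
\end{proposition}
\begin{pf}
Put $q=W'$ and, for $|q|<1$, define $\mu$ by $q'=\frac12(1-q^2)(1+\mu)$. Let $\mathcal O$ be the set of $(q,\mu)$ with $|q|<1$ and $[\mu,1,-\frac{1-q}{1+q}]\in\Gamma$, and let $Y(q,\mu)$ be the value of $f$ on this matrix. Both partial derivatives of $Y$ are positive. Equation (\ref{eq:ode}) says that $e^{-2W}=\frac12(1-q^2)Y$. Differentiating, we find that its solutions correspond to the orbits of
\begin{equation}
q'=\tfrac12(1-q^2)(1+\mu),\qquad Y'=q(\mu-1)Y, \label{eq:system}
\end{equation}
which is a smooth system on $\mathcal O$.

We first study it near $A_*$. Write $x=q+\beta$ and $z=e^{-2W}$. Admissibility forces $q'>0$ where $x=0$, so the condition $x\ge0$ is preserved. We claim that, as long as $x\ge0$ and $x+|q'|$ is small,
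\begin{equation}
-Cx\le q'\le Cz-cx. \label{eq:corner}
\end{equation}
Indeed $A(q)=A_*+xD$ with $D=D_*+O(x)$. If $q'<-Cx$ with $C$ large, Lemma~\ref{le:trans} would put
$A_*=A(q)+q'P_t+|q'|(P_t-xD/|q'|)$ in $\Gamma$, which is false. For small $c$ the same lemma gives $A(q)-cxP_t\in\Gb$, and then $z\ge c_0(q'+cx)$. This proves the claim.

Suppose $\beta=0$. For large $S$ there is a solution with $W(0)=S$, $q(0)=0$, and $q'(0)$ small and positive. Since $q\ge0$ we have $z\le e^{-2S}$, so (\ref{eq:corner}) gives $q+|q'|\le Ce^{-2S}$. Thus the orbit never leaves the region where (\ref{eq:corner}) holds. It exists for all $t\ge0$, because $z$ has a positive lower bound on bounded intervals. Integrating (\ref{eq:corner}) we get $c(W(t)-S)\le C\int_0^te^{-2W}$. If $e^{-W}$ were integrable, then $W$ would be bounded, which is absurd. This proves (ii).

Suppose $\beta>0$, and consider the orbit starting at $x=0$, $q'=1/j$. While $x+|q'|$ is small we have $\beta z\le z'\le2z$, and so $x'\le Cz'$. Hence $x+|q'|\le Cz$. These estimates therefore persist until $z$ reaches a small value $z_0$ independent of $j$. Translate $t$ so that this happens at $t=0$. The initial values of $z$ tend to zero, so the initial times tend to $-\infty$. A subsequence converges to an orbit on $(-\infty,0]$ with $0<z\le z_0e^{\beta t}$, $x\ge0$ and $x+|q'|\le Cz$. In particular $W+\beta t$ has a limit at $-\infty$.

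We now follow this orbit forward. Where $\mu=1$ we have $Y'=0$ and $q'>0$, so $\mu'<0$. Thus $\mu<1$ is preserved, while $\mu>1-N$ throughout $\mathcal O$. For $0<Y<Y_1=Y(0,1)$ define $\mu_0(Y)<1$ by $f([\mu_0,1,-1])=Y$, and set
\[
E(q,Y)=-\log(1-q^2)+\int_{f(\lambda^{(d)})}^Y\frac{1+\mu_0(s)}{1-\mu_0(s)}\,\frac{ds}s .
\]
Since $\lambda^{(d)}\in\Gamma$, we have $\mu_0(0+)<-1$. Also $1-\mu_0\le C(Y_1-Y)$ near $Y_1$. Hence $E\to+\infty$ at the boundary of the rectangle $(-1,1)\times(0,Y_1)$. For small $z_0$ the orbit lies in this rectangle at $t=0$. By (\ref{eq:system}),
\[
E'=\frac{2q\,(\mu-\mu_0(Y))}{1-\mu_0(Y)},
\]
which is negative for $q\ne0$ because $Y$ increases in both variables. So the forward orbit stays in a compact subset of $\mathcal O$. Its limit set is an invariant subset of $\{q=0\}$, and hence is the point $(0,-1)$. A final translation in $t$ makes the limit of $W+\beta t$ equal to zero.
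\end{pf}

When $\beta>0$ we set $W_S(t)=W(t-S/\beta)$. These are the dilates of the radial solution. In both cases $W_S'$ and $W_S''$ are bounded independently of $S$, $\int_0^\infty e^{-W_S}=\infty$, $W_S-t\to-\infty$ as $t\to\infty$, and
\begin{equation}
W_S-S+\beta t\to0\quad\text{in }C^2_{\rm loc}([0,\infty))\quad\text{as }S\to\infty. \label{eq:Wlimit}
\end{equation}

\section{Function spaces and local estimates}

After multiplying $g$ by a constant, we may assume that Fermi coordinates are defined up to distance $2$ from $\Sigma$. Modify $\rho$ where $\rho>1$ so that it is smooth on $\MS$ and remains greater than $1$ there, and put $t=-\log\rho$. When working near one component of $\Sigma$ we drop the index $i$; quantities such as $d$ and $\beta$ depend on this component.

The punctured tube $\{0<\rho\le1\}$ is $[0,\infty)\times X$, where $X$ is the unit normal bundle. The normal connection defines on it the metric $g_0=dt^2+d\theta^2+e^{2t}g_\Sigma$. The metric
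\[
\bar g=\rho^{-2}g
\]
differs from $g_0$ by $O(\rho)$, together with all derivatives. It is therefore complete on $\MS$ and has bounded geometry. Unless we say otherwise, derivatives, balls and H\"older norms refer to $\bar g$. We write $|w|_j=\sum_{l\le j}|\nabla^lw|$, which is a function on $\MS$.

Set
\[
\cA[w]=\bar g^{-1}A_{e^{-2w}\bar g},\qquad F[w]=f(\cA[w]),
\]
with the convention that $f=0$ outside $\Gamma$. Thus $w$ is admissible exactly when $F[w]>0$, and the equation to be solved is
\begin{equation}
F[w]=e^{-2w}. \label{eq:main}
\end{equation}
By (\ref{eq:conf}),
\begin{equation}
F[w_1]\le F[w_2]\quad\text{at any interior local maximum of }w_1-w_2. \label{eq:touch}
\end{equation}

In the tube, let $P_t$, $P_\theta$, $P_y$ be the orthogonal projections on $\del_t$, on the tangent spaces of the fibres of $X$, and on the remaining directions. The $g$-Hessian of $\rho$ is $\rho^{-1}P_\theta+O(1)$. Applying (\ref{eq:conf}) to $u=w-t$, we obtain for a function $w(t)$, with $q=w'$,
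\begin{equation}
\cA[w]=\rho^2g^{-1}A_g+A(q)+q'P_t+O(\rho|1-q|). \label{eq:radial}
\end{equation}
Let $\Delta_\theta$ and $\Delta_y$ be the vertical and horizontal Laplacians of $X\to\Sigma$. Both commute with averaging over the fibres, and $\Delta_y=\Delta_\Sigma$ on functions which are constant on the fibres. Computing with $g_0$ we find, up to errors $O(\rho|\varphi|_2)$,
\begin{equation}
P_t\cdot\nabla^2\varphi=\varphi_{tt},\qquad P_\theta\cdot\nabla^2\varphi=\Delta_\theta\varphi,\qquad P_y\cdot\nabla^2\varphi=\rho^2\Delta_y\varphi+d\,\varphi_t. \label{eq:traces}
\end{equation}

Apart from standard elliptic theory \cite{GT}, we need the following estimate of Chen \cite[Theorem 1(a)]{C}. For $\sigma_k$ it goes back to Guan and Wang \cite{GW}.

\begin{proposition}\label{pr:chen}
Let $u$ be an admissible $C^4$ solution of $f(g^{-1}A_{e^{-2u}g})=h(x,u)>0$ in a geodesic ball of a Riemannian manifold. Then $|\nabla u|+|\nabla^2u|$ is bounded in the ball of half the radius. The bound depends only on the radius, the local geometry, and an upper bound for $h$ and its first and second derivatives along the graph of $u$. It does not depend on $\inf h$.
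\end{proposition}

We fix $C_*$ so that, if $F[w]=h(x)>0$ and $|h|_2\le1$ in a unit ball of $\MS$, then $|\nabla w|+|\nabla^2w|\le C_*$ at its centre. Where $h$ also has a positive lower bound, $\cA[w]$ stays in a compact subset of $\Gamma$. The Evans--Krylov and Schauder estimates then apply.

\section{Construction of approximate solutions}

Fix $\delta\in(0,\frac14]$ such that, for every component, $\delta\le c_0/2$ and $[-1-\delta,1,0]\in\Gamma$. One more smallness condition, depending only on $f$ and the $d_i$, will be imposed in \S6.1. Given $\rho_0<1/10$, let $\chi(\rho)$ be a cutoff function equal to $1$ for $\rho\le\rho_0$ and to $0$ for $\rho\ge2\rho_0$.

The next lemma joins the tail $-\beta t$ of the radial solution to the admissible metric $g$. The slow bending used for this is in the spirit of the connected sum construction in \cite{GLW}.

\begin{lemma}\label{le:outer}
Suppose that $g$ is admissible. If $\rho_0$ is small, then:
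\begin{enumerate}
\item There is a smooth admissible function $v$ on $\MS$ such that, for $\rho\le\rho_0$,
\[
v=s_0-\beta t-K_-\rho^\delta+v_1,\qquad |v_1|_2\le C\rho^{2\delta},
\]
where $s_0$ and $K_->0$ are constants depending on the component.
\item For every $K\ge1/\delta$ and $\rho\le\rho_0$, we have $\cA[-\beta t+K\rho^\delta]\notin\Gb$.
\end{enumerate}
\end{lemma}
\begin{pf}
For $0<\rho_1\le1$ let
\[
v=t-\frac{1+\beta}\delta\,\chi\,\log\big(1+(\rho_1/\rho)^\delta\big).
\]
This has the required expansion. Put $\omega=\rho^\delta/(\rho^\delta+\rho_1^\delta)$ and $m=(1+\beta)(1-\omega)$. For $\rho\le\rho_0$ we have $v'=1-m$ and $v''=-\delta\omega m$. Since $A(1-m)/m=[-1,1,0]+\frac m2[1,-1,-1]$ is affine in $m$, (\ref{eq:radial}) becomes
\[
\cA[v]=\rho^2g^{-1}A_g+\frac{m(1-\omega)}{1+\beta}A_*+m\omega\big([-1-\delta,1,0]+O(\rho/\omega)\big).
\]
Here $\rho/\omega\le2\rho^{1/2}$. So for small $\rho_0$, independent of $\rho_1$, the first and third terms are in $\Gamma$ and the second is in $\Gb$. On $\{\rho\ge\rho_0\}$ the metric $e^{-2v}\bar g$ tends smoothly to $g$ as $\rho_1\to0$, so it is admissible there for small $\rho_1$.

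For the second assertion let $\tau=\delta K\rho^\delta\ge\rho^\delta$. Then $q=-\beta-\tau$, $q'=\delta\tau$ and $A(q)=A_*-\tau D_*+\frac12\tau^2A''$. With $\ell$ as in Lemma~\ref{le:trans},
\[
\ell\cdot\cA[-\beta t+K\rho^\delta]\le-(c_0-\delta)\tau+C\rho(1+\tau).
\]
This is negative if $\rho_0$ is small, independently of $K$.
\end{pf}

We fix $\rho_0$ and $v$. Near each component let $U=W_{S+s_0}(t)$, and define the approximate solution
\[
w_S=\chi U+(1-\chi)(S+v).
\]
If $\beta>0$ we put $T=(S+s_0)/\beta$ and $\epsilon=e^{-T}$, so that $U(t)=W(t-T)$. If $\beta=0$ we put $T=\infty$. By (\ref{eq:Wlimit}), $\nabla w_S$ and $\nabla^2w_S$ are bounded independently of $S$. Writing $A_0=A(U')+U''P_t$, we have
\begin{equation}
\cA[U]=A_0+O(\rho),\qquad f(A_0)=e^{-2U}. \label{eq:error}
\end{equation}

\section{Outline of the proof}

We look for a solution of (\ref{eq:main}) of the form $w=w_S+\varphi+\zeta$, where $\varphi$ and $\zeta$ are $O(\rho^\delta)$. There are three regions. In the \emph{core}, where $\rho$ is at most a fixed multiple of $\epsilon$, $A_0$ lies in a compact subset of $\Gamma$. We may linearize there, but the zeroth order term has the wrong sign for the maximum principle. In the \emph{neck}, $A_0$ is close to the boundary point $A_*$, and we use Lemma~\ref{le:trans} instead. In the \emph{exterior} we use Lemma~\ref{le:outer}. A component with $\beta=0$ has no core.

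Given $\zeta$, we choose $\varphi$ by solving a linear equation near the core. It makes $w_S+\varphi$ an approximate solution there of
\[
F[w]=h,\qquad h=e^{-2(w_S+\varphi+\zeta)}.
\]
With $h$ regarded as a given function, this equation does satisfy the maximum principle, and we solve it exactly between two barriers. Writing the solution as $w_S+\varphi+\tilde\zeta$ defines a map $\zeta\mapsto\tilde\zeta$. Its fixed points solve (\ref{eq:main}).

\section{The linearized operator}

In this section $\beta>0$, and we work on $[0,\infty)\times X$. No constant depends on $T$.

\subsection{Coefficients and supersolutions}

Write $f'(A_0)=[f_t,f_\theta,f_y]$. By (\ref{eq:conf}) and (\ref{eq:traces}), the model for the linearization of $F$ at $U$ is $f_tL_0$, and that for (\ref{eq:main}) is $f_tL$, where
\[
L_0=\del_t^2+b\,\del_t+a_1\Delta_\theta+a_2\rho^2\Delta_y,\qquad L=L_0+V,
\]
\[
a_1=\frac{f_\theta}{f_t},\quad a_2=\frac{f_y}{f_t},\quad b=\frac{f'(A_0)\cdot A'(U')}{f_t},\quad V=\frac{2e^{-2U}}{f_t}.
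\]
These four coefficients are fixed smooth functions of $t-T$.

As $t-T\to-\infty$, $A_0\to A_*$. By Lemma~\ref{le:neg}, $f_t$ and $f_y$ are then comparable to $\cF(A_0)$, and so is $f_\theta$ because $f'(A_0)\cdot A_0>0$. Moreover $V\to0$, and eventually $b\ge c_0$ by Lemma~\ref{le:trans}. As $t-T\to+\infty$, $A_0\to A(0)$, where $f_t=f_y$. Hence $b\to d$ and $V\to V_\infty>0$. It follows that all four coefficients are bounded on $\RR$, and that $a_1,a_2$ have positive lower bounds. Their derivatives are bounded on each half-line $t\ge T-R$.

Choose $\gamma>0$ so that the roots of $x^2+d\,x+V_\infty$ have real parts less than $-\gamma$. The last condition on $\delta$ is that $\delta<\gamma$.

On the first spherical harmonics, $L$ gives rise to the ordinary differential operator $L_1=\del_t^2+b\,\del_t+V-(N-1)a_1$.

\begin{lemma}\label{le:weights}
There are a constant $c_1>0$ and positive functions $Z(t)$, $Z_0(t)$, $Z_\delta(t)$, comparable to $\rho^\delta$, $1$, $\rho^\delta$ respectively, such that
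\[
L_0Z\le-c_1\rho^\delta,\qquad L_1Z_\nu\le-c_1\rho^\nu\quad(\nu=0,\delta).
\]
Moreover $|Z|_2\le C\rho^\delta$, and for $t\le T-C$ the difference $Z-\rho^\delta$ is a constant of size $O(\epsilon^\delta)$.
\end{lemma}
\begin{pf}
It suffices to construct the functions on $\RR$ for $T=0$, and then to translate them and multiply by constants. Suppose that $B$ is continuous and that $B\ge\alpha+c$ for large $|t|$, where $\alpha,c>0$. Choose a smooth $\kappa\le B-c$ equal to $\alpha$ for large $|t|$, and define $\phi$ by
\[
\phi'=-\alpha\exp\Big(-\alpha t+\int_{-\infty}^t(\alpha-\kappa)\Big),\qquad \phi(+\infty)=0.
\]
Then $\phi$ and $-\phi'$ are comparable to $e^{-\alpha t}$, and $\phi''+B\phi'=(B-\kappa)\phi'\le c\phi'$. Taking $B=b$ and $\alpha=\delta$ gives $Z$.

As in \cite{MP}, translation of the radial solution in a normal direction produces a positive solution of $L_1J=0$, namely $J=e^t(1-W')$. One may also check this from the derivative of (\ref{eq:ode}) and the first identity in (\ref{eq:basic}). The function $J$ is comparable to $e^t$, and $L_1(J\phi)=J(\phi''+B\phi')$ with $B=b+2J'/J$. Since $B\ge2$ for large $|t|$, we may take $\alpha=1+\nu$ and $Z_\nu=J\phi$.
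\end{pf}

\subsection{A uniform approximate right inverse}

Let $\mathcal E_R$ be the space of $C^1$ functions $\psi$, supported in $\{t\ge T-R\}$, for which $\|\psi\|=\sup\rho^{-\delta}|\psi|_1$ is finite.

\begin{proposition}\label{pr:G}
Let $R,\eta>0$. For $T\ge R+4$ there is a linear map $G:\mathcal E_R\to C^{2,1/2}_{\rm loc}(\{t>0\})$ such that, for $t\ge1$,
\[
|LG\psi-\psi|\le\eta\|\psi\|\rho^\delta,\qquad |G\psi|_2\le C(R,\eta)\,\|\psi\|\min(\rho,\epsilon)^\delta .
\]
For each $R'$, the $C^{2,1/2}$ norm of $G\psi$ on $\{t\ge\max(1,T-R')\}$ is at most $C(R,R',\eta)\|\psi\|$. If $\psi_j$ is bounded in $\mathcal E_R$ and tends to zero locally uniformly, then $G\psi_j\to0$ in $C^{2,1/4}_{\rm loc}(\{t\ge1\})$.
\end{proposition}
\begin{pf}
Write $\psi=\psi_0+\psi_1$, where $\psi_0$ is the average over the fibres of $X$. We define $G\psi=\varphi_0+\varphi_1$, treating the two parts separately.

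Suppose first that $L\varphi_1=\psi_1$ on $[0,t_1]\times X$, where $\varphi_1$ has zero boundary values and zero fibre averages. Let $Q(t,y)$ be the $L^2$ norm of $\varphi_1$ on the fibre. Parallel transport is an isometry of the fibres, and their first nonzero eigenvalue is $N-1$. Differentiating $Q^2$ and using the Cauchy--Schwarz inequality, we get
\[
(L_1+a_2\rho^2\Delta_\Sigma)Q\ge-\|\psi_1\|_{L^2(S^{N-1})}\quad\text{where }Q>0.
\]
Evaluating this at a positive maximum of $Q/Z_\nu$ gives
\begin{equation}
Q\le C\rho^\nu\sup\rho^{-\nu}|\psi_1|,\qquad\nu=0,\delta. \label{eq:Q}
\end{equation}
In particular $L$ is injective on such functions. Since $L_0$ is invertible on them, so is $L$, by the Fredholm alternative. Letting $t_1\to\infty$, we obtain a solution $\varphi_1$ on $[0,\infty)\times X$ which satisfies (\ref{eq:Q}). Comparison with $Z_0$ shows that there is only one solution with zero averages for which $Q$ vanishes at $t=0$ and at infinity. So $\varphi_1$ depends linearly on $\psi$.

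For the average we solve a Cauchy problem in the direction of $\Sigma$, after smoothing the data. For $0<\tau\le1$ the heat semigroup of $\Sigma$ satisfies, in the supremum norm,
\[
\|e^{\tau\Delta_\Sigma}h-h\|_\infty\le C\tau^{1/2}\|\nabla_\Sigma h\|_\infty,
\]
\[
\tau^{1/2}\|\nabla_\Sigma e^{\tau\Delta_\Sigma}h\|_\infty+\tau\|\Delta_\Sigma e^{\tau\Delta_\Sigma}h\|_\infty\le C\|h\|_\infty .
\]
Hence $\Delta_\Sigma^je^{\tau\Delta_\Sigma}=(\Delta_\Sigma e^{\tau\Delta_\Sigma/j})^j$ has norm at most $(Cj/\tau)^j$. Put $\tilde\psi(t)=e^{\kappa\rho^2\Delta_\Sigma}\psi_0(t)$. If $\kappa=\kappa(\eta)$ is small, then
\begin{equation}
|\tilde\psi-\psi_0|\le\eta\|\psi\|\rho^\delta,\qquad |\tilde\psi|_1\le C(\eta)\|\psi\|\rho^\delta. \label{eq:smooth}
\end{equation}

For $t\ge s\ge T-R$, let $H_0(t,s)$ solve $(\del_t^2+b\,\del_t+V)H_0=0$, with $H_0=0$ and $\del_tH_0=1$ at $t=s$. Since $b\to d$ and $V\to V_\infty$,
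\[
|H_0(t,s)|\le C(R)\min(t-s,1)\,e^{-\gamma(t-s)}.
\]
Define $H_{j+1}(t,s)=-\int_s^tH_0(t,r)\,a_2(r)e^{-2r}H_j(r,s)\,dr$. Then, with $r_0=s$,
\begin{align*}
|H_j(t,s)|&\le C^{j+1}e^{-\gamma(t-s)}\int_{s<r_1<\dots<r_j}\ \prod_{l=1}^j(r_l-r_{l-1})e^{-2r_l}\,dr_1\cdots dr_j\\
&=C^{j+1}e^{-\gamma(t-s)}\frac{e^{-2js}}{4^j(j!)^2}.
\end{align*}
Set $\varphi_0=0$ for $t\le T-R$, and otherwise
\[
\varphi_0(t)=\sum_{j\ge0}\int_{T-R}^tH_j(t,s)\,\Delta_\Sigma^j\tilde\psi(s)\,ds .
\]
We have $e^{-2js}\|\Delta_\Sigma^j\tilde\psi(s)\|_\infty\le(Cj/\kappa)^j\|\psi_0(s)\|_\infty$, and $\sum(Cj/\kappa)^j(j!)^{-2}$ converges. So the series converges locally uniformly, and it still does so after applying any power of $\Delta_\Sigma$. The operator $\del_t^2+b\,\del_t+V$ sends the first term to $\tilde\psi$, and each later term to $-a_2\rho^2\Delta_\Sigma$ of the preceding one. Therefore $L\varphi_0=\tilde\psi$, and
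\begin{equation}
|\varphi_0(t)|\le C(R,\eta)\int_{T-R}^te^{-\gamma(t-s)}\|\psi_0(s)\|_\infty\,ds. \label{eq:phi0}
\end{equation}

The first estimate of the proposition is now (\ref{eq:smooth}). By (\ref{eq:Q}), (\ref{eq:phi0}) and $\delta<\gamma$, the $L^2$ norm of $\varphi=G\psi$ on unit balls is at most $C\|\psi\|\min(\rho,\epsilon)^\delta$. On any half-line $t\ge T-R'$ the Schauder estimates give the stated bounds for its derivatives.

It remains to bound $|\varphi|_2$ for $1\le t\le T-R-1$, where $L\varphi=0$ but we have no uniform control of the $t$-derivatives of the coefficients. In a coordinate box $(t,x')$ of unit size the equation reads $\varphi_{tt}+b\varphi_t+\mathcal D\varphi=0$. Here $\mathcal D$ is uniformly elliptic in $x'$, and all $x'$-derivatives of its coefficients are bounded. Caccioppoli's inequality, applied successively, bounds all $\del_{x'}^\alpha\varphi$ in $H^1$ on smaller boxes by the $L^2$ norm of $\varphi$. The equation then bounds all $\del_{x'}^\alpha\varphi_{tt}$ in $L^2$. By Sobolev embedding, $\del_{x'}^\alpha\varphi$ and $\del_{x'}^\alpha\varphi_t$ are bounded pointwise, and by the equation so is $\varphi_{tt}$.

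For the last assertion, note that $\sup|\psi_j|\to0$. Hence $G\psi_j\to0$ in $L^2_{\rm loc}$ by (\ref{eq:Q}) and (\ref{eq:phi0}). The $C^{2,1/2}$ bound improves this to convergence in $C^{2,1/4}_{\rm loc}$.
\end{pf}

\section{The equation with prescribed right hand side}

We now solve $F[w]=h$ between barriers. Li and Nguyen \cite{LN} used barriers in a similar way to construct Green's functions with isolated poles. We reduce to a problem on the closed manifold $M$ by means of the following lemma, in which $g$ need not be admissible.

\begin{lemma}\label{le:cap}
Suppose that all $\lambda^{(d_i)}\in\Gb$. Let $e^{-2u}g$ be an admissible $C^2$ metric on $\MS$ with $u\to-\infty$ at $\Sigma$. For every $r>0$ there is an admissible $C^2$ metric on $M$, conformal to $g$, which equals $e^{-2u}g$ for $\rho\ge r$.
\end{lemma}
\begin{pf}
The matrix $[1,1,0]-A(0)$ is positive definite, so $[1,1,0]\in\Gamma$. For large $K$, the metric $e^{-2K\rho^2}g$ is therefore admissible along $\Sigma$, and hence in a tube $\{\rho\le r_1\}$ with $r_1<r$. For $\phi>0$, the metric $\phi^{-2}g$ is admissible if and only if
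\[
B[\phi]=\nabla^2\phi-\frac{|\nabla\phi|^2}{2\phi}g+\phi A_g\in\Gamma,
\]
where derivatives and eigenvalues refer to $g$.

Let $m(a_1,a_2)=\int\max(a_1,sa_2)\vartheta(s)\,ds$, where $\vartheta$ is a smooth probability density with mean $1$ and support in $(\frac12,2)$. On the positive quadrant $m$ is smooth, convex and homogeneous of degree one, and its partial derivatives $m_1,m_2$ are nonnegative. It equals $\max(a_1,a_2)$ unless $\frac12<a_1/a_2<2$. Convexity, Euler's identity and the Cauchy--Schwarz inequality give
\[
B[m(\phi_1,\phi_2)]\ge m_1B[\phi_1]+m_2B[\phi_2].
\]
Take $\phi_1=e^u$ and $\phi_2=\eta e^{K\rho^2}$ in the tube, with $\eta$ small. Then $m(\phi_1,\phi_2)$ equals $\phi_1$ near $\rho=r_1$ and $\phi_2$ near $\Sigma$, and it defines an admissible metric.
\end{pf}

\begin{proposition}\label{pr:frozen}
Let $h\in C^{2,1/4}_{\rm loc}(\MS)$ be positive, with $|h|_2\le1$ for $\rho\ge\rho_0/3$. Let $\underline w\in C^2(\MS)$ and $\overline w\in C^2(\{0<\rho\le\rho_0\})$ satisfy
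\begin{itemize}
\item $F[\underline w]>h$ and $F[\overline w]<h$ on their respective domains;
\item $\underline w<\overline w$ near $\Sigma$, and $\underline w-t\to-\infty$ at $\Sigma$;
\item $\del_t\overline w<-C_*$ on $\{\rho=\rho_0\}$.
\end{itemize}
Then $F[w]=h$ has a solution $w\in C^4(\MS)$ with $w\ge\underline w$ everywhere and $w\le\overline w$ for $\rho\le\rho_0$. Two solutions whose difference tends to zero at $\Sigma$ are equal.
\end{proposition}
\begin{pf}
Put $u=w-t$, $\underline u=\underline w-t$, $\overline u=\overline w-t$, and $F_g[u]=f(g^{-1}A_{e^{-2u}g})=\rho^{-2}F[w]$. Fix a small $r<\rho_0/6$. By Lemma~\ref{le:cap} and approximation in $C^2$, there is a smooth $u_0$ on $M$ with $F_g[u_0]>0$ such that
\[
u_0\ge\underline u\ \text{ and }\ F_g[u_0]>\rho^{-2}h\ \text{ for }\rho\ge r,\qquad u_0<\overline u\ \text{ for }\rho=r .
\]
Modify $\rho^{-2}h$ in $\{\rho<r\}$ to obtain $h_1\in C^{2,1/4}(M)$ with $0<h_1<F_g[u_0]$. Modify $\overline u$ in the same set so that it is $C^2$ across $\Sigma$ and greater than $u_0$ for $\rho\le r$. Let $\chi_r\ge0$ be a cutoff function equal to $1$ for $\rho\le r$ and to $0$ for $\rho\ge2r$. Choose $\Lambda>0$ so that
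\begin{equation}
F_g[\overline u]<h_1e^{\Lambda(\overline u-u_0)}\quad\text{for }\rho\le r. \label{eq:Lambda}
\end{equation}

For $0\le s\le1$ consider the equation on $M$
\[
F_g[u]=\big((1-s)F_g[u_0]+sh_1\big)\,e^{\Lambda\chi_r(u-u_0)}.
\]
It is solved by $u_0$ when $s=0$. Its linearization at any solution has a nonpositive zeroth order coefficient which is not identically zero, so it is invertible. By (\ref{eq:touch}), every solution satisfies $u\ge u_0$. By (\ref{eq:basic}),
\[
\Delta_gu-\tfrac{n-2}2|\nabla u|_g^2+\tr_gA_g\ge nF_g[u].
\]
Integrating over $M$ bounds $\int|\nabla u|_g^2$ and $\int_{\rho\le r}e^{\Lambda(u-u_0)}$, uniformly in $s$. By Poincar\'e's inequality $u$ is bounded in $L^2$, and since $\Delta_gu\ge-C$ it is bounded above. Proposition~\ref{pr:chen} and the Evans--Krylov and Schauder estimates give bounds in $C^{4,1/4}$. The continuity method therefore provides a solution $u_r$ for $s=1$.

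We claim that $u_r\le\overline u$ for $\rho\le\rho_0$. The function $u_r+t$ solves $F[w]=h$ for $\rho\ge2r$, so its gradient is at most $C_*$ on $\{\rho=\rho_0\}$. Thus $\del_t(u_r-\overline u)>0$ there, and the maximum of $u_r-\overline u$ is interior. At this maximum $F_g[\overline u]\ge F_g[u_r]\ge h_1$, so it lies in $\{\rho<r\}$. By (\ref{eq:Lambda}) it is not positive. This proves the claim. The local estimates now allow us to let $r\to0$ along a subsequence, and we obtain $w$.

Finally, if $w_1,w_2$ are admissible, then
\begin{equation}
F[w_1]-F[w_2]=\Big(\int_0^1f'\big(s\cA[w_1]+(1-s)\cA[w_2]\big)ds\Big)\cdot\big(\cA[w_1]-\cA[w_2]\big). \label{eq:diff}
\end{equation}
The right side is a linear elliptic operator, without zeroth order term, applied to $w_1-w_2$. Uniqueness follows from the strong maximum principle.
\end{pf}

\section{The fixed point argument}

We now prove Theorem~\ref{th:exist}. Near components with $\beta=0$ we set $Z=\rho^\delta$; there all sets of the form $\{t\ge T-R\}$ are empty, and the conditions below which involve $L$ or $V$ are omitted.

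Fix $K_+$ with $\delta K_+\rho_0^\delta\ge C_*+1$, and define
\begin{align*}
w^-&=S+v+\chi\,(U-S-s_0+\beta t)-K_-\chi\,(Z-\rho^\delta)&&\text{on }\MS,\\
w^+&=U+K_+Z&&\text{for }\rho\le\rho_0 .
\end{align*}
For $\rho\le\rho_0$ we have $w_S=U$ and $w^-=U-K_-Z+v_1$.

The following constants are chosen in order, and none of them depends on $S$.
\begin{enumerate}
\item $C_2$ is an upper bound for $C_*+1+|\nabla w_S|+|\nabla^2w_S|$.
\item $C_1$ is such that $|\xi|\le C_1\rho^\delta$ on $\MS$ whenever $w^-\le w_S+\xi\le w^+$ for $\rho\le\rho_0$ and $|\nabla\xi|\le C_2$ for $\rho\ge\rho_0$.
\item $\eta_1>0$ satisfies $2\eta_1\le c_1K_\pm$ for all components, and $R$ is such that $C_1V\le\eta_1/2$ for $t\le T-R+1$.
\item $C_3$ has the following property. Let $\tilde L$ be an operator whose coefficients are uniformly close enough to those of $L_0$ on $\{t\ge T-R-1\}$. If $|\xi|\le C_1\rho^\delta$ and $|\tilde L\xi|\le2\eta_1\rho^\delta$ on this set, then $|\nabla\xi|\le C_3\rho^\delta$ for $t\ge T-R$. Such a constant exists by the interior $W^{2,p}$ estimates with $p>n$.
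\end{enumerate}
Let $\cB$ be the set of $\zeta\in C^{2,1/4}_{\rm loc}(\MS)$ with
\[
|\zeta|\le C_1\rho^\delta,\qquad|\nabla\zeta|+|\nabla^2\zeta|\le C_2,\qquad|\nabla\zeta|\le C_3\rho^\delta\ \text{ for }t\ge T-R .
\]
This is a nonempty closed convex subset of a Fr\'echet space.

Let $\chi_R$ be a fixed cutoff function of $t-T$, equal to $0$ for $t\le T-R$ and to $1$ for $t\ge T-R+1$. For $\zeta\in\cB$ the function $\psi=-\chi_RV\zeta$ is bounded in $\mathcal E_R$, independently of $S$. Fix $\eta$ so that $\eta\|\psi\|\le\eta_1/2$ for all such $\psi$. Put $\varphi=\chi G\psi$ near the components with $\beta>0$, and $\varphi=0$ elsewhere. Near these components, Proposition~\ref{pr:G} and the choice of $R$ give
\begin{equation}
|L\varphi+V\zeta|\le\eta_1\rho^\delta\ \text{ for }\rho\le\rho_0,\qquad|\varphi|_2\le C_4\min(\rho,\epsilon)^\delta . \label{eq:phi}
\end{equation}
In particular $\sup|\varphi|_2\to0$ as $S\to\infty$. Set $h=e^{-2(w_S+\varphi+\zeta)}$. All the estimates which follow are uniform in $\zeta\in\cB$.

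\begin{lemma}\label{le:barriers}
There is a constant $R'\ge R+2$ such that, for large $S$, we have $|h|_2\le1$ outside the sets $\{t>T-R'+1\}$, and the functions $\underline w=w^-+\varphi$ and $\overline w=w^++\varphi$ satisfy the hypotheses of Proposition~\ref{pr:frozen}.
\end{lemma}
\begin{pf}
By Proposition~\ref{pr:ode}, the quantity $e^{-2U}+|U'+\beta|+|U''|$ is as small as we wish for $0\le t\le T-R'+1$, once $R'$ and $S$ are large. Since $|h|_2\le Ce^{-2w_S}$, the first assertion follows. We verify the differential inequalities in each of the three regions.

The neck is the set $\{\rho\le\rho_2,\ t\le T-R'\}$, where $\rho_2\le\rho_0$ is to be chosen. For large $R'$ we have $Z'=-\delta\rho^\delta$ there. Put $\tau_\pm=\delta K_\pm\rho^\delta$. By (\ref{eq:conf}) and (\ref{eq:radial}),
\[
\cA[\underline w]=A_0+\tau_-D_-,\qquad \cA[\overline w]+\tau_+D_+=A_0,
\]
where
\[
|D_\pm-D_*|\le\delta+C\big(|U'+\beta|+\rho^\delta+\rho^{-\delta}|\varphi|_2\big).
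\]
By (\ref{eq:phi}), $\rho^{-\delta}|\varphi|_2\le C_4e^{-\delta R'}$. Also $|h-f(A_0)|\le Ce^{-2U}\rho^\delta$. Choose $\rho_2$ small and $R'$ large. Then, for large $S$, we have $|h-f(A_0)|<c_0\tau_\pm$ and Lemma~\ref{le:trans} applies. It gives $F[\underline w]\ge f(A_0)+c_0\tau_->h$. It also gives $F[\overline w]\le f(A_0)-c_0\tau_+<h$ wherever $\overline w$ is admissible; elsewhere $F[\overline w]=0$. We now fix $\rho_2$ and $R'$.

In the core $\{t\ge T-R'\}$, $A_0$ lies in a fixed compact subset of $\Gamma$, and $\rho\le e^{R'}\epsilon$ tends to zero as $S\to\infty$. If $|\xi|_2=O(\rho^\delta)$, Taylor's formula, (\ref{eq:traces}) and (\ref{eq:error}) give
\begin{equation}
F[U+\varphi+\xi]-h=f_t\big(L\varphi+V\zeta+L_0\xi+O(\rho^{2\delta})\big). \label{eq:core}
\end{equation}
Take $\xi=-K_-Z+v_1$ and then $\xi=K_+Z$. For large $S$ the two inequalities follow from (\ref{eq:phi}), Lemma~\ref{le:weights} and the choice of $\eta_1$.

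In the exterior $\{\rho\ge\rho_2\}$ we use (\ref{eq:Wlimit}), (\ref{eq:phi}) and Lemma~\ref{le:weights}. As $S\to\infty$, $h\to0$ uniformly, and
\[
\underline w-S\to v,\qquad\overline w-S\to s_0-\beta t+K_+\rho^\delta
\]
in $C^2$. By Lemma~\ref{le:outer}, $F[\underline w]>h$ and $F[\overline w]=0$ for large $S$. The same limit gives $\del_t\overline w<-C_*$ on $\{\rho=\rho_0\}$.

Finally $\overline w-\underline w=(K_++K_-)Z-v_1$ is positive near $\Sigma$, and $\underline w-t\to-\infty$ there because $U-t$ does.
\end{pf}

Let $w$ be the solution of $F[w]=h$ given by Proposition~\ref{pr:frozen}, and define
\[
\mathcal K(\zeta)=\tilde\zeta=w-w_S-\varphi .
\]

\begin{lemma}\label{le:K}
For large $S$, $\mathcal K$ is a continuous map of $\cB$ into itself, with relatively compact image.
\end{lemma}
\begin{pf}
Outside the cores, Lemma~\ref{le:barriers} gives $|\nabla w|+|\nabla^2w|\le C_*$, so $|\nabla\tilde\zeta|+|\nabla^2\tilde\zeta|\le C_2$ there. Since $w$ lies between the barriers, the choice of $C_1$ gives $|\tilde\zeta|\le C_1\rho^\delta$ everywhere.

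On $\{t\ge T-R'-2\}$ the functions $w$, $|h|_2$ and $1/h$ are bounded independently of $S$. By Proposition~\ref{pr:chen} and the Evans--Krylov and Schauder estimates, $w$ is bounded in $C^{2,1/2}$ on the core. So is $U+\varphi$, by Proposition~\ref{pr:G}. Since $|\tilde\zeta|\le C\epsilon^\delta$ on the core, interpolation shows that $|\tilde\zeta|_2\to0$ uniformly there as $S\to\infty$. Hence the bound by $C_2$ holds everywhere.

Next, by (\ref{eq:diff}), we have in the core
\[
h-F[U+\varphi]=F[w]-F[U+\varphi]=f_t\tilde L\tilde\zeta,
\]
where $\tilde L$ is linear. Because $|\tilde\zeta|_2$, $|\varphi|_2$ and $\rho$ tend to zero there, the coefficients of $\tilde L-L_0$ tend to zero uniformly. By (\ref{eq:core}) with $\xi=0$ and (\ref{eq:phi}), $|\tilde L\tilde\zeta|\le2\eta_1\rho^\delta$ for large $S$. The choice of $C_3$ gives the remaining bound, so $\tilde\zeta\in\cB$.

Now fix $S$. On compact subsets of $\MS$, $|h|_2$ and $1/h$ are bounded uniformly in $\zeta$. So $w$ is bounded in $C^{2,1/2}_{\rm loc}$, as is $\varphi$, and $\mathcal K(\cB)$ is relatively compact. If $\zeta_j\to\zeta$ in $\cB$, then $\varphi_j\to\varphi$ by Proposition~\ref{pr:G}, and hence $h_j\to h$. Every limit point of the solutions $w_j$ solves $F[w]=h$ and differs from $w_S+\varphi$ by $O(\rho^\delta)$. By uniqueness, $\mathcal K(\zeta_j)\to\mathcal K(\zeta)$.
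\end{pf}

By the Schauder--Tychonoff theorem, $\mathcal K$ has a fixed point $\zeta$. Then $w=w_S+\varphi+\zeta$ is an admissible solution of (\ref{eq:main}), and it is smooth by elliptic regularity. Near $\Sigma$ we have $w=U(t)+O(\rho^\delta)$. Since $|\nabla t|=1$ there and $\int^\infty e^{-U}dt=\infty$, the metric $\hat g_S=e^{-2w}\bar g$ is complete. The remaining assertions of Theorem~\ref{th:exist} follow from (\ref{eq:Wlimit}) and Proposition~\ref{pr:ode}.

\section{The proofs completed}

Theorem~\ref{th:exist} gives (c)$\Rightarrow$(a) in Theorem~\ref{th:main}, and (a)$\Rightarrow$(b) is trivial. It remains to prove (b)$\Rightarrow$(c). Let $\hat g=e^{-2w}\bar g=e^{-2u}g$ be complete and admissible on $\MS$. We now assume nothing about $g$ or the $d_i$; the formulas of \S3 remain valid. Since $\Gamma\subset\Gamma_1$, the scalar curvature of $\hat g$ is positive.

\subsection{The bound on the dimension}

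\begin{proposition}\label{pr:dim}
For every component, $\lambda^{(d)}\in\Gb$.
\end{proposition}
\begin{pf}
Suppose that $A(0)\notin\Gb$ for some component, and work in a small tube $\{\rho\le r\}$ around it. Separate $A(0)$ from $\Gb$ by a linear functional, and average this over $O(d+1)\times O(N-1)$. We obtain $\ell=[1,\ell_\theta,1]\ge0$, nonnegative on $\Gb$, with $\ell\cdot A(0)<0$. Since $d\ge1$, $\ell\cdot A''\le0$.

We first show that $w$ is not bounded above in the tube. Let $\phi=ct+2K\rho^{1/2}$ and $\tau=K\rho^{1/2}$, where $c,K>0$. Then $\phi'=c-\tau$ and $\phi''=\tau/2$, so (\ref{eq:radial}) gives
\[
\ell\cdot\cA[\phi]\le\ell\cdot A(0)+d\,c-\tau/2+C\rho(1+\tau).
\]
If $c$ and $r$ are small, this is negative in the tube for every $K$, and so $F[\phi]=0$. If $w$ were bounded above, $w-\phi$ would attain a maximum in the tube. For large $K$ this maximum is not on $\{\rho=r\}$, which contradicts (\ref{eq:touch}).

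Decreasing $r$, we can find $\eta>0$ such that $F[\phi]=0$ in the tube whenever $|\nabla\phi|+|\nabla^2\phi|\le\eta$. Since $\bar g$ has bounded geometry, there is a radius $D$ with the following property: for every $x$ there is such a function $\phi$ with $\phi(x)=0$ and $\phi=1$ on $\del B(x,D)$. Indeed, we may compose a smoothing of the distance from $x$ with a slowly varying function. If $\rho(x)\le e^{-D}r$, then by (\ref{eq:touch}) the maximum of $w-\phi$ on $\overline{B(x,D)}$ is on the boundary. Thus there is a point $x'$ at distance $D$ from $x$ with $w(x')\ge w(x)+1$.

Start at a point $x_0$ of the tube where $w$ exceeds its maximum on $\{e^{-D}r\le\rho\le r\}$. The last step can then be repeated indefinitely. We obtain points $x_j$, with consecutive distances $D$ and $w(x_j)\ge w(x_0)+j$. In particular $\rho(x_j)\to0$.

The function $\Phi=e^{-(n-2)w/2}$ satisfies $\Delta_{\bar g}\Phi\le C\Phi$. The weak Harnack inequality holds for exponents less than $n/(n-2)$, and hence for $2/(n-2)$. It gives
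\[
\int_{B(x_j,D+2)}e^{-w}\le Ce^{-w(x_j)}\le Ce^{-j}.
\]
Let $\hat d$ be the $\hat g$-distance from a fixed point, so that $|\nabla\hat d|\le e^{-w}$. By the $L^1$ Poincar\'e inequality, the averages of $\hat d$ over $B(x_j,1)$ and $B(x_{j+1},1)$ differ by at most $Ce^{-j}$. So these averages are bounded. This is impossible, because completeness means that $\hat d\to\infty$ at $\Sigma$.
\end{pf}

\subsection{Admissibility of the conformal class}

The following fact is known in greater generality, see \cite{CHY,MQ}. We include a short proof for our case.

\begin{lemma}\label{le:blowup}
$u\to-\infty$ at $\Sigma$.
\end{lemma}
\begin{pf}
In this proof we use the metric $g$. The positive function $\Phi=e^{-(n-2)u/2}$ satisfies $\Delta_g\Phi\le C\Phi$ on $\MS$. By Proposition~\ref{pr:dim}, $\Sigma$ has codimension at least three. It is therefore polar, and $\Phi$ extends to a supersolution on $M$.

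Suppose that $u$ is bounded below along a sequence tending to $x\in\Sigma$. The weak Harnack inequality gives $\int_{B(x,r)}e^{-u}\le Cr^n$ for all small $r$. Summing over dyadic annuli, we see that $e^{-u}\,\mathrm{dist}(\cdot,x)^{1-n}$ is integrable near $x$. In polar coordinates, this says that almost every short geodesic issuing from $x$ has finite $\hat g$-length. This contradicts completeness.
\end{pf}

By Proposition~\ref{pr:dim} and Lemmas~\ref{le:blowup} and~\ref{le:cap}, $M$ carries an admissible $C^2$ metric conformal to $g$. Approximating the conformal factor gives a smooth one. This finishes the proof of Theorem~\ref{th:main}.

Theorem~\ref{th:sphere} is the case $f=\sigma_k^{1/k}$, since the round metric is admissible and $\overline{\Gamma_k}=\{\sigma_1\ge0,\dots,\sigma_k\ge0\}$.

\begin{thebibliography}{99}

\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. 155 (1985).

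\bibitem{CHY} S.-Y. A. Chang, F. Hang and P. Yang, \emph{On a class of locally conformally flat manifolds}, Int. Math. Res. Not. (2004).

\bibitem{C} S.-Y. S. Chen, \emph{Local estimates for some fully nonlinear elliptic equations}, Int. Math. Res. Not. (2005); arXiv:math/0510652.

\bibitem{EG} M. F. Espinal and M. d. M. Gonz\'alez, \emph{A gluing construction of singular solutions for a fully non-linear equation in conformal geometry}, arXiv:2404.05965.

\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{G} M. d. M. Gonz\'alez, \emph{Singular sets of a class of locally conformally flat manifolds}, Duke Math. J. 129 (2005).

\bibitem{GLW} P. Guan, C.-S. Lin and G. Wang, \emph{Schouten tensor and some topological properties}, Comm. Anal. Geom. 13 (2005).

\bibitem{GW} P. Guan and G. Wang, \emph{Local estimates for a class of fully nonlinear equations arising from conformal geometry}, Int. Math. Res. Not. (2003).

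\bibitem{LLM} J. Li, Y. Liu and X.-N. Ma, \emph{A model-threshold dimension bound and sharp critical ends for smooth singular sets of constant positive $\sigma_k$-curvature metrics}, arXiv:2608.16571.

\bibitem{LN} Y. Y. Li and L. Nguyen, \emph{Existence and uniqueness of Green's functions to nonlinear Yamabe problems}, Comm. Pure Appl. Math. 76 (2023); arXiv:2001.00993.

\bibitem{LT} M. Lin and N. Trudinger, \emph{On some inequalities for elementary symmetric functions}, Bull. Austral. Math. Soc. 50 (1994).

\bibitem{MQ} S. Ma and J. Qing, \emph{Linear potentials and applications in conformal geometry}, arXiv:2209.02823.

\bibitem{MP} R. Mazzeo and F. Pacard, \emph{A construction of singular solutions for a semilinear elliptic equation using asymptotic analysis}, J. Differential Geom. 44 (1996); arXiv:dg-ga/9410004.

\bibitem{MS} L. Mazzieri and A. Segatti, \emph{Constant $\sigma_k$-curvature metrics with Delaunay type ends}, Adv. Math. 229 (2012); arXiv:1008.0490.

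\bibitem{P} F. Pacard, \emph{The Yamabe problem on subdomains of even-dimensional spheres}, Topol. Methods Nonlinear Anal. 6 (1995).

\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. 92 (1988).

\bibitem{SS} A. Silva Santos, \emph{Solutions to the singular $\sigma_2$-Yamabe problem with isolated singularities}, arXiv:1507.00053.

\bibitem{V} J. Viaclovsky, \emph{Conformal geometry, contact geometry, and the calculus of variations}, Duke Math. J. 101 (2000).

\end{thebibliography}

\end{document}
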